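\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newcommand{\E}{\mathbb E}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\cF}{\mathcal F}
\newcommand{\cB}{\mathcal B}
\newcommand{\cG}{\mathcal G}
\newcommand{\avg}[1]{\langle #1\rangle}
\newcommand{\norm}[1]{\lVert #1\rVert}
\newcommand{\qEA}{q_{\mathrm{EA}}}
\DeclareMathOperator{\tr}{Tr}
\DeclareMathOperator{\Av}{Av}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\title{Continuous Symmetry Breaking for Long-Range Vector Spin Glasses}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

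\begin{abstract}
We consider XY, Heisenberg and general $O(n)$ spin glasses on $\Z^d$. The couplings are independent centred Gaussian variables with variances $|x-y|^{-d-\alpha}$. For all $n\ge2$, $d\ge1$ and $0<\alpha<d$ we prove that the rotation symmetry is spontaneously broken at low temperature: the Edwards--Anderson order parameter is positive, and it tends to one as the temperature tends to zero. We also show that the squared two-point function, averaged over a box of side $L$, is at least $\exp(-C(\log\log L)^2)$. At high temperature the order parameter vanishes. In one and two dimensions the condition $\alpha<d$ is optimal.
\end{abstract}

\section{Introduction}

A vector spin glass consists of unit vectors $S_x\in\R^n$, indexed by lattice sites, with energy $-\sum J_{xy}\,S_x\cdot S_y$. The couplings $J_{xy}$ are independent and centred, so that no configuration is preferred on average. The cases $n=2$ and $n=3$ are the XY and Heisenberg spin glasses. Edwards and Anderson \cite{EA} proposed that at low temperature each spin nevertheless freezes in a direction selected by the disorder. This is detected by the \emph{order parameter} $\qEA$, the overlap that two copies of the system retain when an attraction between them is switched off after the infinite-volume limit; see \cite{EG}.

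In the \emph{long-range} model the variances $s_{xy}=\E J_{xy}^2$ decay as $|x-y|^{-d-\alpha}$ with $\alpha>0$. They are summable, so the model is not of mean-field type. The exponent $\alpha$ interpolates between the Sherrington--Kirkpatrick model and short-range models. Two neighbouring blocks of side $\ell$ interact, at distances of order $\ell$, with a random energy of size $\ell^{(d-\alpha)/2}$. This leads to the prediction of a spin glass phase for $\alpha<d$, made by Kotliar, Anderson and Stein \cite{KAS} for the Ising chain and extended to vector spins in \cite{BMY}. In the customary notation $J_{xy}\sim|x-y|^{-\sigma}$ for $d=1$, this is the range $1/2<\sigma<1$.

For vector spins the prediction is delicate, since a block can relax by twisting. Whether the spins order together with their chiralities has been studied numerically in \cite{VK,SY}. For $n=\infty$, numerical work \cite{BWM} places the threshold at $\sigma=3/4$ instead of $\sigma=1$.

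The rigorous results for the vector model concern the absence of order. Fr\"ohlich and Zegarli\'nski \cite{FZ} analysed the high-temperature phase. Van Enter and Fr\"ohlich \cite{EF} excluded continuous symmetry breaking for $d=2$ and $\alpha>2$. The standard routes to continuous symmetry breaking use a ferromagnetic bias, through reflection positivity \cite{FILS} or through the Nishimori identities \cite{AMMSS,GS}. For centred couplings and Ising spins we mention the local order at fixed distances proved in \cite{CU}, the zero-temperature results of \cite{Cha}, and the proofs of order on Migdal--Kadanoff lattices \cite{CE,Pei}, where an exact recursion is available. To our knowledge, a low-temperature phase has not been established for the long-range model with any $n\ge2$ and $\alpha>0$.

In this paper we prove that $\qEA>0$ at low temperature for every $n\ge2$, throughout the predicted range $0<\alpha<d$. The spin glass susceptibility then grows almost as fast as the volume. For $d=1,2$ this determines all exponents $\alpha$ for which the symmetry is broken.

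Our strategy has a parallel in the work of Erd\H os, Knowles, Yau and Yin \cite{EKYY} on random band matrices. They derive a closed equation for local averages $T$ of the squared resolvent entries. The equation forces $T$ to spread out in space, the Ward identity limits its total mass, and the two facts together give an improved local bound which can be iterated. Our argument is similar in outline, though it uses none of their estimates.

The role of the resolvent is taken by the covariance matrix $C$ of the spins, conditioned on a noisy measurement of the configuration. The strength $\eta$ of the measurement acts as the imaginary part of the spectral parameter, and the relation $-\partial_\eta\E\tr C\asymp\E\tr C^2$ acts as the Ward identity. Let $T_{AA'}$ be the average of $\E C_{xy}^2$ over two blocks $A$ and $A'$. To first order in the couplings between the blocks we have $C_{AA'}\sim\beta\, C_{AA}JC_{A'A'}$, which suggests the ladder relation
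\begin{equation}\label{ladder}
T_{AA'}\;\sim\; t\,T_{AA}\,T_{A'A'}\,,\qquad t=\beta^2\sum_{x\in A,\,y\in A'}s_{xy}\,.
\end{equation}
Thus fluctuations inside blocks should produce correlations between blocks. By the Ward identity, a block cannot be strongly correlated with many others once a few of them have been measured. Hence measuring a few blocks should remove the macroscopic fluctuations in almost all of them.

The expansion behind \eqref{ladder} requires $t\ll1$, whereas we need $t\gg1$. Our main new ingredient is a nonperturbative, one-sided substitute for \eqref{ladder}, Theorem~\ref{thm:T}. It follows from an integration by parts in the couplings, along a direction built from two configurations. Its loss is only logarithmic in the strength of the measurement, and this is what allows an iteration over scales, in the spirit of Dyson \cite{Dys}, for all $\alpha<d$.

Two ideas are borrowed. Coupling a system to an equilibrium configuration goes back to Franz and Parisi \cite{FP}. The fact that a few observations decorrelate most pairs of variables is the pinning lemma of Montanari \cite{Mon}; see \cite{Eld,EM} for Gaussian versions.

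\section{Formulation of the results}

\subsection{Setup}
Fix $d\ge1$, $n\ge2$ and $\alpha>0$. Let $\Lambda=\{1,\dots,L\}^d$, with distances measured in the maximum norm. To each unordered pair $x\ne y$ in $\Lambda$ we attach an independent centred Gaussian variable $J_{xy}$ of variance $s_{xy}$. We assume that
\begin{equation}\label{s}
s_{xy}\;\ge\; c_0\,|x-y|^{-d-\alpha}\,,\qquad \sum_{y\neq x}s_{xy}\;\le\; C_0\,,
\end{equation}
with positive constants independent of $L$. This covers the power law with free or periodic boundary conditions.

Let $\mathrm dS$ be the product of the uniform probability measures on the unit sphere of $\R^n$. For an external field $h=(h_x)_{x\in\Lambda}$, $h_x\in\R^n$, set
\[
Z(h)\;=\;\int\exp\Big(\beta\sum_{\{x,y\}}J_{xy}\,S_x\cdot S_y+\sum_xh_x\cdot S_x\Big)\,\mathrm dS\,.
\]
We denote the corresponding Gibbs average by $\avg{\cdot}_h$, and write $\avg{\cdot}=\avg{\cdot}_0$. The same brackets are used for independent copies $S,S'$. With the overlap $q=L^{-d}\sum_xS_x\cdot S'_x$, define
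\[
q_L(\lambda)\;=\;\E\,\frac{\avg{q\,\mathrm e^{\lambda L^dq}}}{\avg{\mathrm e^{\lambda L^dq}}}\,,\qquad
\qEA(\beta)\;=\;\lim_{\lambda\downarrow0}\,\liminf_{L\to\infty}\,q_L(\lambda)\,.
\]
The function $q_L$ is nondecreasing, and $q_L(0)=0$ by symmetry. The spin glass susceptibility is
\[
\chi_L\;=\;L^{-d}\sum_{x,y\in\Lambda}\E\avg{S_x\cdot S_y}^2\,.
\]
Throughout, $C$, $c$ and $C_1$ denote positive constants depending only on $d,n,\alpha,c_0,C_0$. For matrices, $\norm{\cdot}$ is the Hilbert--Schmidt norm and a dot is the associated scalar product.

\subsection{Symmetry breaking and correlations}
Our estimates are expressed through the control parameter
\[
\mathcal N_L\;=\;\exp\big(C_1(\log\log L)^2\big)\,,
\]
where $C_1$ is fixed in Section~\ref{sec:order}. It grows more slowly than any power of $L$.

\begin{theorem}[Symmetry breaking]\label{thm:main}
Let $0<\alpha<d$. For every $\delta>0$ there exist $\beta_0$ and $L_0$ such that the following holds for $\beta\ge\beta_0$ and $L\ge L_0$.
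\begin{enumerate}
\item[(i)] For all $\lambda>0$,
\[
q_L(\lambda)\;\ge\;1-\delta-\frac{\mathcal N_L}{\lambda L^d}\,.
\]
In particular, $\qEA(\beta)\to1$ as $\beta\to\infty$.
\item[(ii)] There is a random external field $h$, depending on $J$ and on auxiliary randomness, such that
\[
\E\sum_{x\in\Lambda}|h_x|^2\;\le\;(n+1)\,\mathcal N_L^2\,,\qquad
L^{-d}\sum_{x\in\Lambda}\E\,|\avg{S_x}_h|^2\;\ge\;1-\delta\,.
\]
\end{enumerate}
\end{theorem}

The first sum in (ii) is not divided by the volume. The next result involves neither an external field nor a coupling of replicas.

\begin{theorem}[Correlations]\label{thm:chi}
Let $0<\alpha<d$. There exist $\beta_0$ and $L_0$ such that $\chi_L\ge c\,L^d/\mathcal N_L$ for $\beta\ge\beta_0$ and $L\ge L_0$.
\end{theorem}

\begin{remark}
We expect that $\chi_L\ge cL^d$ at low temperature, but we do not prove this. The factor $\mathcal N_L$ accumulates over the order $\log\log L$ steps of our iteration. It has no effect on $\qEA$.
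\end{remark}

\subsection{The phase transition}
The following two statements are versions, for our order parameter, of results in \cite{FZ} and \cite{EF}. We give short proofs in Appendix~\ref{app}.

\begin{proposition}\label{prop:high}
Let $\alpha>0$. If $\beta\le c$, then $q_L(\lambda)\le2\lambda$ for $0\le\lambda\le1$, and $\chi_L\le2n$.
\end{proposition}

\begin{proposition}\label{prop:MW}
Let $d\in\{1,2\}$ and $s_{xy}=|x-y|^{-d-\alpha}$ with $\alpha\ge d$. Then $\qEA(\beta)=0$ for all $\beta$.
\end{proposition}

Together with Theorem~\ref{thm:main} they give the following.

\begin{corollary}[Phase transition]
For $0<\alpha<d$ the order parameter vanishes for small $\beta$ and is positive for large $\beta$. For $d\in\{1,2\}$ and $s_{xy}=|x-y|^{-d-\alpha}$, it is positive for some $\beta$ if and only if $\alpha<d$.
\end{corollary}

\section{Preliminaries}\label{sec:prelim}

From now on $S$ is a random configuration whose law given $J$ is $\avg{\cdot}$, and $\E$ averages over all randomness.

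\begin{definition}[Measurements]
A \emph{profile} is a deterministic function $\eta:\Lambda\to[0,\infty)$, and its \emph{strength} is $|\eta|=\sum_x\eta_x$. A \emph{measurement} with profile $\eta$ is the random field
\[
h_x\;=\;\eta_xS_x+\sqrt{\eta_x}\,z_x\,,
\]
where the $z_x$ are independent standard Gaussian vectors in $\R^n$, independent of $(J,S)$. Different measurements always have independent noises. An \emph{observation algebra} is a $\sigma$-algebra generated by $J$ and finitely many measurements.
\end{definition}

Since $|S_x|=1$, the law of $h$ given $S$ has density $\exp(\sum_xh_x\cdot S_x-|\eta|/2)$ with respect to the law of the noise $(\sqrt{\eta_x}z_x)$. Let $\cF$ be an observation algebra whose measurements have sum $g$. By Bayes' formula, the law of $S$ given $\cF$ is $\avg{\cdot}_g$. Given $\cF$, a family of further measurements with sum $h$ and total profile $\eta$ has density
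\begin{equation}\label{density}
\mathrm e^{-|\eta|/2}\,Z(g+h)/Z(g)
\end{equation}
with respect to the law of its noises. A sum of measurements is a measurement whose profile is the sum of the profiles. Hence $\E|\avg{S_x}_h|^2$ is nondecreasing in the profile.

We write $I(\cdot\,;\cdot\,|\,\cdot)$ for conditional mutual information.

\begin{lemma}\label{lem:info}
(i) Let $h$ be a family of measurements of total strength $N$. Then $I(h;S\,|\,J)\le N/2$. The relative entropy of the law of $h$ given $J$, with respect to the law of the noises, is also at most $N/2$.

(ii) If $\iota=\log(\mathrm dP/\mathrm dP')$ for probability measures $P,P'$, and $I=\E_P\,\iota$, then $\E_P|\iota|\le I+\sqrt{2I}$.
\end{lemma}

\begin{proof}
Given $S$, the relative entropy of $h$ with respect to the noises equals $N/2$. For each $J$ this is the sum of the two nonnegative quantities in (i). For (ii), the inequality $p\log(p'/p)\le p'-p$ bounds the expected negative part of $\iota$ by the total variation distance. This is at most $\sqrt{I/2}$ by Pinsker's inequality.
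\end{proof}

For $A\subset\Lambda$, let $\sigma_A$ be the $A\times n$ matrix with rows $|A|^{-1/2}S_x$, so that $\norm{\sigma_A}=1$. For an observation algebra $\cF$ define
\[
m_A(\cF)=\E[\sigma_A|\cF]\,,\qquad
C_{AA'}(\cF)=\E[\sigma_A\sigma_{A'}^{\mathsf T}|\cF]-m_Am_{A'}^{\mathsf T}\,,\qquad
T_{AA'}(\cF)=\E\norm{C_{AA'}}^2\,.
\]
Thus $T_{AA'}$ is the average over $A\times A'$ of the squared truncated two-point function. The matrix $C_{AA}$ is positive semidefinite with trace at most one.

A \emph{unit measurement of $A$} is a measurement whose profile $w$ is supported in $A$, with $w_x\ge1/|A|$ on $A$ and $|w|\le2$. By rescaling the sum of $r$ unit measurements we obtain an estimator
\begin{equation}\label{est}
\widehat\sigma_A\;=\;\sigma_A+\text{noise},
\end{equation}
where the noise has independent centred entries of variance at most $1/r$. It is independent of $J$, $S$ and all other measurements.

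\begin{lemma}[Ward inequality]\label{lem:ward}
Let $\cF^+$ be obtained from $\cF$ by adding a unit measurement of $A$. Then, for any $A'\subset\Lambda$,
\[
T_{AA'}(\cF)\;\le\;2n\,\E\norm{m_{A'}(\cF^+)-m_{A'}(\cF)}^2\,.
\]
\end{lemma}

\begin{proof}
Condition on $\cF$. Regard $\sigma_{A'}$ and $\sigma_A$ as vectors, and let $\Sigma$ be their cross-covariance matrix. The covariance of the estimator \eqref{est} from the new measurement has operator norm at most $2$. Hence the estimator $m_{A'}+\frac12\Sigma(\widehat\sigma_A-m_A)$ of $\sigma_{A'}$ improves the mean square error of $m_{A'}$ by at least $\norm{\Sigma}^2-\frac24\norm{\Sigma}^2$. The conditional expectation $m_{A'}(\cF^+)$ does at least as well. Finally $\norm{C_{AA'}}^2\le n\norm{\Sigma}^2$, since the entries of $C_{AA'}$ are the traces of the $n\times n$ blocks of $\Sigma$.
\end{proof}

The next lemma bounds the fluctuations of overlaps. The power of $R$ in part (ii) is essential for us.

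\begin{lemma}\label{lem:fluct}
Let $\cF_0\subset\cF_1\subset\cdots$ be observation algebras such that each step adds a unit measurement of $A$, and possibly other measurements. Write $C_r=C_{AA}(\cF_r)$.
\begin{enumerate}
\item[(i)] Let $S'$ be a sample from $\avg{\cdot}$, independent of everything else given $J$. Let $1\le s\le r$, and let $v$ be a bounded $A\times n$ matrix measurable with respect to $\cF_{r-s}$ and $S'$. Then $\E\tr(v^{\mathsf T}C_rv)\le\frac ns\,\E\norm{v}^2$.
\item[(ii)] For $R=2^p$ with an integer $p\ge0$,
\[
\frac1R\sum_{r=R}^{2R-1}\E\tr(\sigma_A^{\mathsf T}C_r\sigma_A)\;\le\;\frac{2n(p+3)^2}{R}\,.
\]
\end{enumerate}
\end{lemma}

\begin{proof}
Write $m_r=m_A(\cF_r)$. The left-hand side in (i) equals $\E\norm{v^{\mathsf T}(\sigma_A-m_r)}^2$, which is the least mean square error in estimating $v^{\mathsf T}\sigma_A$ from $\cF_r$ and $S'$. The estimator $v^{\mathsf T}\widehat\sigma_A$, built from the last $s$ unit measurements, has error at most $\frac ns\E\norm v^2$.

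For (ii), put $a_r=\E\norm{m_r}^2$, a nondecreasing sequence in $[0,1]$, and decompose
\[
\sigma_A\;=\;m_{r-R}+\sum_{l=1}^p\big(m_{r-2^{l-1}}-m_{r-2^l}\big)+(m_r-m_{r-1})+(\sigma_A-m_r)\,.
\]
For the four types of terms $v$, the quantity $\E\tr(v^{\mathsf T}C_rv)$ is bounded respectively by
\[
\frac nR\,,\qquad \frac{n}{2^{l-1}}\big(a_{r-2^{l-1}}-a_{r-2^l}\big)\,,\qquad a_r-a_{r-1}\,,\qquad 2n(a_{r+1}-a_r)\,.
\]
The first two bounds follow from (i), and the third from $C_r\le1$. For the last term the quantity equals $T_{AA}(\cF_r)$, and we use Lemma~\ref{lem:ward}. Each bound sums over $R\le r<2R$ to at most $2n$. There are $p+3$ terms, so the claim follows from the triangle inequality for the seminorm $(\sum_r\E\tr(v_r^{\mathsf T}C_rv_r))^{1/2}$.
\end{proof}

Finally, we need an integration by parts formula. We use the following case of the Brascamp--Lieb inequality \cite[Theorem 4.1]{BL}: if $X$ has density $\mathrm e^{-U}$ with $\nabla^2U\ge1/t$, then $\operatorname{Var}(V\cdot X)\le t\norm V^2$ for every fixed $V$.

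\begin{lemma}\label{lem:ibp}
Suppose that, given a $\sigma$-algebra $\cG$, the random vector $X$ has density proportional to
\[
\exp\big(-\norm X^2/2t+b\cdot X-F(X)\big)\,,
\]
where $F$ is smooth and convex with bounded gradient. Let $V$ be a bounded vector and $\iota$ a smooth function of $X$ whose directional derivative satisfies $|\partial_V\iota|\le M$ for a constant $M$. Here $b,F,V,\iota$ may depend measurably on $\cG$. Then
\[
(\E\,\partial_V\iota)^2\;\le\;4M\,\E|\iota|\,\big(t^{-1/2}\,\E\norm V+2\,\E|\partial_VF|\big)\,.
\]
\end{lemma}

\begin{proof}
The variable $\xi=V\cdot X/t-V\cdot b+\partial_VF$ has conditional mean zero. Centring its terms separately and using the Brascamp--Lieb inequality, we get $\E|\xi|\le t^{-1/2}\E\norm V+2\E|\partial_VF|$. For $u>0$, integration by parts gives
\[
\E\big[(1-\tanh^2(\iota/u))\,\partial_V\iota\big]\;=\;\E\big[u\tanh(\iota/u)\,\xi\big]\,.
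\]
Since $\tanh^2x\le|x|$, we obtain $|\E\,\partial_V\iota|\le u\,\E|\xi|+M\,\E|\iota|/u$. It remains to optimize over $u$.
\end{proof}

\section{Self-consistent inequality for $T$}\label{sec:T}

In this section $A$ and $A'$ are disjoint subsets of $\Lambda$, and $t>0$ satisfies
\begin{equation}\label{t}
\beta^2s_{xy}\,|A|\,|A'|\;\ge\; t\qquad(x\in A,\ y\in A')\,.
\end{equation}
Fix an observation algebra $\cB$, called the background, and two further sequences of unit measurements, one of $A$ and one of $A'$. Let $\cF_{a,b}$ be generated by $\cB$, the first $a$ measurements of $A$, and the first $b$ measurements of $A'$. We abbreviate $m_A^{a,b}=m_A(\cF_{a,b})$, and similarly for $C$.

Fix integers $0\le r<r'$. The response of each block to its own measurements is
\[
\Delta=m_A^{r',0}-m_A^{r,0}\,,\qquad \Delta'=m_{A'}^{0,r'}-m_{A'}^{0,r}\,.
\]
We quantify the dependence between the blocks in two ways. First, let $I$ be the mutual information, given $\cB$, between the first $r'$ measurements of $A$ and the first $r'$ measurements of $A'$. Second, define $\varepsilon\ge0$ by
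\[
\varepsilon^2\;=\;\sum_{a\in\{r,r'\}}\Big(\E\norm{m_A^{a,r'+1}-m_A^{a,0}}^2+\E\norm{m_{A'}^{r'+1,a}-m_{A'}^{0,a}}^2\Big)\,.
\]
We also set
\[
\Gamma\;=\;\E\tr(\sigma_A^{\mathsf T}C^{r,r}_{AA}\sigma_A)+\E\tr(\sigma_{A'}^{\mathsf T}C^{r,r}_{A'A'}\sigma_{A'})\,.
\]

\begin{theorem}\label{thm:T}
With a constant $C$ depending only on $n$,
\begin{equation}\label{Tineq}
\E\norm{\Delta\Delta'^{\mathsf T}}^2\;\le\; C\varepsilon+C\big(I+\sqrt I\,\big)^{1/2}\Big(\frac1{\sqrt t}+\frac1{r+1}+\Gamma\Big)^{1/2}\,.
\end{equation}
\end{theorem}

\begin{remark}
To compare \eqref{Tineq} with \eqref{ladder}, treat the number of measurements as a continuous variable, as in \cite{GSV}. Roughly, $\E\norm\Delta^2$ is then an integral of $T_{AA}$, while $\varepsilon^2$ and $I$ are single and double integrals of $T_{AA'}$. So \eqref{Tineq} bounds a product of diagonal entries of $T$ by an off-diagonal one. This interpretation is not used in the proofs.
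\end{remark}

\begin{proof}[Proof of Theorem~\ref{thm:T}]
We shall apply Lemma~\ref{lem:ibp}. By \eqref{t} we may write
\[
\beta J_{xy}\;=\;(|A||A'|)^{-1/2}X_{xy}+\beta\widetilde J_{xy}\qquad(x\in A,\ y\in A')\,,
\]
where $X$ has independent $N(0,t)$ entries and is independent of $\widetilde J$. For the other pairs put $\widetilde J_{xy}=J_{xy}$. Given $J$, this splitting is taken independent of $S$ and of the measurements. The matrix $X$ enters the Gibbs weight through the factor $\mathrm e^{X\cdot\Phi}$, where $\Phi=\sigma_A\sigma_{A'}^{\mathsf T}$ and $\norm\Phi\le1$. Let $Z_{a,b}$ and $\avg{\cdot}_{a,b}$ be the partition function and Gibbs average whose field is the sum of the measurements in $\cF_{a,b}$.

Let $\widetilde S$ be a sample from $\avg{\cdot}_{r,r}$, independent of everything else given $\cF_{r,r}$. Let $\cG$ be generated by $\widetilde J$, $S$, $\widetilde S$ and all the noises. All measurements are $\cG$-measurable. The law of $X$ given $\cG$ therefore has the form required in Lemma~\ref{lem:ibp}, with
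\[
b=\Phi(S)+\Phi(\widetilde S)\,,\qquad F=\log Z(0)+\log Z_{r,r}\,.
\]
We choose
\[
V=(\sigma_A-\widetilde\sigma_A)(\sigma_{A'}-\widetilde\sigma_{A'})^{\mathsf T}\,,\qquad
\iota=\log\frac{Z_{r',r'}\,Z_{r,r}}{Z_{r',r}\,Z_{r,r'}}\,.
\]
Then $\norm V\le4$ and $|\partial_V\iota|\le16$. We estimate the three expectations in Lemma~\ref{lem:ibp} in turn.

\medskip\noindent\emph{The size of $\iota$.}
Condition on $\cF_{r,r}$, and consider the measurements numbered $r+1,\dots,r'$ of the two blocks. By \eqref{density}, $\mathrm e^{\iota}$ is the density of their joint law with respect to the product of the two marginals. Thus $\E\iota$ is their mutual information given $\cF_{r,r}$, which is at most $I$ by the chain rule. Lemma~\ref{lem:info}(ii) and Jensen's inequality yield
\begin{equation}\label{e1}
\E|\iota|\;\le\; I+\sqrt{2I}\,.
\end{equation}

\noindent\emph{The derivative of $F$.}
We have $\partial_VF=V\cdot\avg{\Phi}+V\cdot\avg{\Phi}_{r,r}$. For any configuration $S'$,
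\[
|V\cdot\Phi(S')|\;\le\;\tfrac12\norm{(\sigma_A-\widetilde\sigma_A)^{\mathsf T}\sigma'_A}^2+\tfrac12\norm{(\sigma_{A'}-\widetilde\sigma_{A'})^{\mathsf T}\sigma'_{A'}}^2\,.
\]
Let $S'$ be a new sample from either $\avg{\cdot}$ or $\avg{\cdot}_{r,r}$. Given $\cF_{r,r}$ and $S'$, the configurations $S$ and $\widetilde S$ are independent with law $\avg{\cdot}_{r,r}$. Hence the right-hand side has expectation
\[
\E\tr(\sigma_A'^{\mathsf T}C_{AA}^{r,r}\sigma'_A)+\E\tr(\sigma_{A'}'^{\mathsf T}C_{A'A'}^{r,r}\sigma'_{A'})\,.
\]
If $S'$ is sampled from $\avg{\cdot}_{r,r}$, this equals $\Gamma$. If $S'$ is sampled from $\avg{\cdot}$, it is at most $2n/r$ by Lemma~\ref{lem:fluct}(i), and at most $2$ when $r=0$. Therefore
\begin{equation}\label{e2}
\E|\partial_VF|\;\le\;\frac{4n}{r+1}+\Gamma\,.
\end{equation}

\noindent\emph{The derivative of $\iota$.}
We have $\partial_V\iota=V\cdot D$, where
\[
D\;=\;\avg{\Phi}_{r',r'}+\avg{\Phi}_{r,r}-\avg{\Phi}_{r',r}-\avg{\Phi}_{r,r'}
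\]
is $\cF_{r',r'}$-measurable. Given $\cF_{r',r'}$, the configurations $S$ and $\widetilde S$ are independent with laws $\avg{\cdot}_{r',r'}$ and $\avg{\cdot}_{r,r}$. Thus
\[
\E[V|\cF_{r',r'}]\;=\;(m_A^{r',r'}-m_A^{r,r})(m_{A'}^{r',r'}-m_{A'}^{r,r})^{\mathsf T}+C_{AA'}^{r',r'}+C_{AA'}^{r,r}\,.
\]
Let $a,b\in\{r,r'\}$. Orthogonality of martingale increments and Lemma~\ref{lem:ward} give
\[
\E\norm{m_A^{a,b}-m_A^{a,0}}^2\le\varepsilon^2\,,\qquad
\E\norm{m_{A'}^{a,b}-m_{A'}^{0,b}}^2\le\varepsilon^2\,,\qquad
T_{AA'}(\cF_{a,b})\le2n\varepsilon^2\,.
\]
In particular, $\avg{\Phi}_{a,b}$ is within $C\varepsilon$ of $m_A^{a,0}(m_{A'}^{0,b})^{\mathsf T}$ in $L^2$. It follows that both $D$ and $\E[V|\cF_{r',r'}]$ are within $C\varepsilon$ of $\Delta\Delta'^{\mathsf T}$ in $L^2$. All these matrices are bounded, so
\begin{equation}\label{e3}
\E\,\partial_V\iota\;\ge\;\E\norm{\Delta\Delta'^{\mathsf T}}^2-C\varepsilon\,.
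\end{equation}
Inserting \eqref{e1}--\eqref{e3} into Lemma~\ref{lem:ibp} proves \eqref{Tineq}.
\end{proof}

\section{Solving the inequality}\label{sec:solve}

The quantity that we propagate from scale to scale is
\[
Q(A,N)\;=\;\sup\Big\{\frac1{|A|}\sum_{x\in A}\E|\avg{S_x}_h|^2\Big\}\,,
\]
where the supremum is over measurements $h$ whose profile is supported in $A$ and has strength at most $N$. The Gibbs measure is always that of the whole box $\Lambda$. The following proposition says that measuring $K$ blocks is almost as informative as measuring each block separately, however many blocks there are.

\begin{proposition}\label{prop:step}
Let $B\subset\Lambda$ be the disjoint union of sets $A_i$, and put $p_i=|A_i|/|B|$. Let $K\ge1$ be an integer and $N\ge4$ a power of two. Suppose that $p_i\le1/K$ for all $i$, and that \eqref{t} holds with $t=N^2$ for every pair $A_i,A_j$ with $i\neq j$. Then
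\[
Q(B,4KN)\;\ge\;\sum_ip_i\,Q(A_i,N)-C(\log N)^{3/2}K^{-1/8}\,.
\]
\end{proposition}

\begin{proof}
Let $\eta^i$ be any profile supported in $A_i$ with strength at most $N$. All unit measurements of $A_i$ in this proof have the profile $w_x=\eta^i_x/N+1/|A_i|$, $x\in A_i$. The total profile of $N$ of them dominates $\eta^i$.

\medskip\noindent\emph{Choice of the background.}
Choose indices $i_1,\dots,i_K,i,j$ independently with law $(p_i)$, and independently choose $k$ uniformly in $\{0,\dots,K-1\}$. These auxiliary choices are held fixed in $\E$, and we denote the average over them by $\Av$. Let $g_l$ be a family of $2N$ unit measurements of $A_{i_l}$, and let $\cB_l$ be generated by $J,g_1,\dots,g_l$. The background is $\cB=\cB_k$. Its total strength is at most $4KN$.

In addition, we attach to each block a sequence of \emph{test} unit measurements, with noises independent of those of the $g_l$. Let $\mu_i(r)$ be the conditional expectation of $\sigma_{A_i}$ given $\cB$ and the first $r$ test measurements of $A_i$. The function $f(r)=\Av\E\norm{\mu_i(r)}^2$ is nondecreasing. Moreover $f(0)\le Q(B,4KN)$, and the supremum of $f(N)$ over the profiles $\eta^i$ is at least $\sum_ip_iQ(A_i,N)$. It therefore suffices to prove
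\begin{equation}\label{goal}
f(N)-f(0)\;\le\; C(\log N)^{3/2}K^{-1/8}\,.
\end{equation}

\noindent\emph{The right-hand side of \eqref{Tineq}.}
Fix $r'\in\{2,4,8,\dots,N\}$. If $r'=2$, set $r=0$. Otherwise choose the integer $r$ uniformly in $[r'/4,r'/2)$, and include this choice in $\Av$. For $i\ne j$ we apply Theorem~\ref{thm:T} to $A_i$, $A_j$ and their test measurements. For $i=j$ we set $\varepsilon=I=\Gamma=0$. We claim that
\begin{equation}\label{pin}
\Av\varepsilon^2\le\frac4K\,,\qquad \Av I\le\frac{r'}K\,,\qquad
\Av\Big(\frac1{\sqrt t}+\frac1{r+1}+\Gamma\Big)\le\frac{C(\log N)^2}{r'}\,.
\end{equation}
To see this, let $Y_a$ denote the first $a$ test measurements of $A_j$, and put $M_l=\E[\sigma_{A_j}|\cB_l,Y_a]$. This is a martingale in $l$, bounded by one. Together with the chain rule and Lemma~\ref{lem:info}(i), this gives
\[
\sum_{l=0}^{K-1}\E\norm{M_{l+1}-M_l}^2\le1\,,\qquad
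\sum_{l=0}^{K-1}I(Y_{r'};g_{l+1}\,|\,\cB_l)\;\le\; I(Y_{r'};S\,|\,J)\;\le\; r'\,.
\]
So the terms with $l=k$ have averages at most $1/K$ and $r'/K$.

For $i\ne j$, the first $2N$ test measurements of $A_i$ can be replaced by $g_{k+1}$ with $i_{k+1}=i$, without changing their joint law with $S$, the data of $\cB_k$, and $Y_a$. Using only $r'+1\le2N$ of them, or fewer, decreases both the mean square increment and the mutual information. Since $i$ and $i_{k+1}$ have the same law, we obtain the bound on $\Av I$ and the bound $1/K$ for two of the four terms of $\Av\varepsilon^2$. The other two follow by exchanging $i$ and $j$.

The last estimate in \eqref{pin} follows from $\sqrt t=N\ge r'$ and Lemma~\ref{lem:fluct}(ii), applied to the filtration $(\cF_{r,r})_{r\ge0}$ with $R=r'/4$. For $r'=2$ we just use $\Gamma\le2$.

By \eqref{pin} we have $\Av(I+\sqrt I)\le2r'K^{-1/2}$. Write $\Delta_i=\mu_i(r')-\mu_i(r)$. We average \eqref{Tineq} and use the Cauchy--Schwarz inequality, whereupon the factors $r'$ cancel. The event $i=j$ has probability at most $1/K$. Hence
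\begin{equation}\label{upper}
\Av\E\norm{\Delta_i\Delta_j^{\mathsf T}}^2\;\le\; C(\log N)\,K^{-1/4}\,.
\end{equation}

\noindent\emph{The left-hand side of \eqref{Tineq}.}
The $n\times n$ matrices $P_i=\Delta_i^{\mathsf T}\Delta_i$ satisfy $\norm{\Delta_i\Delta_j^{\mathsf T}}^2=P_i\cdot P_j$ and $\tr P_i=\norm{\Delta_i}^2$. Therefore
\[
\sum_{i,j}p_ip_j\norm{\Delta_i\Delta_j^{\mathsf T}}^2\;=\;\Big\lVert\sum_ip_iP_i\Big\rVert^2\;\ge\;\frac1n\Big(\sum_ip_i\norm{\Delta_i}^2\Big)^2\,.
\]
By \eqref{upper} and Jensen's inequality,
\[
f(r')-\Av f(r)\;=\;\Av\E\norm{\Delta_i}^2\;\le\; C(\log N)^{1/2}K^{-1/8}\,.
\]
The left-hand side equals $f(2)-f(0)$ for $r'=2$, and is at least $f(r')-f(r'/2)$ otherwise. Summing over the $\log_2N$ values of $r'$ gives \eqref{goal}.
\end{proof}

To start the iteration we need order on a fixed scale. The first step of the following proof is the argument of \cite{CU}.

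\begin{lemma}\label{lem:start}
Suppose that $s_{xy}\ge s>0$ for all $x\ne y$ in $A$. Then
\[
Q(A,N)\;\ge\;1-\frac{n^2}N-\Big(\frac{2n}{\beta\sqrt s}\Big)^{1/2}\,.
\]
\end{lemma}

\begin{proof}
Gaussian integration by parts gives
\[
\E\big[\avg{(S_x\cdot S_y)^2}-\avg{S_x\cdot S_y}^2\big]\;=\;\frac{\E[J_{xy}\avg{S_x\cdot S_y}]}{\beta s_{xy}}\;\le\;\frac1{\beta\sqrt s}\,.
\]
Let $S'$ be a second sample from $\avg{\cdot}$, and put $G=\sigma_A\sigma_A^{\mathsf T}$ and $G'=\sigma'_A\sigma_A'^{\mathsf T}$. Then $\E\norm{G-G'}^2\le2/(\beta\sqrt s)$. Let $\Pi$ be the orthogonal projection in $\R^A$ onto the column space of $\sigma'_A$. Since $G$ has rank at most $n$ and $(1-\Pi)G'=0$,
\[
\norm{(1-\Pi)\sigma_A}^2\;=\;\tr\big((1-\Pi)G(1-\Pi)\big)\;\le\;\sqrt n\,\norm{G-G'}\,.
\]
A measurement $h$ with the constant profile $N/|A|$ on $A$ gives an estimator \eqref{est} with noise variance $1/N$. The estimator $\Pi\widehat\sigma_A$ then has mean square error at most $\sqrt n\,\E\norm{G-G'}+n^2/N$. The best estimator of $\sigma_A$ from $(J,h,S')$ is $\avg{\sigma_A}_h$, and its error is $1-\E\norm{\avg{\sigma_A}_h}^2$.
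\end{proof}

\section{Bounds on the order parameter and the correlations}\label{sec:order}

In this section $0<\alpha<d$ and $\beta\ge1$.

\subsection{Iteration over scales}
Choose $\kappa>1$ such that $\gamma=2d-\kappa^2(d+\alpha)>0$, and set $C_1=\log2/(\log\kappa)^2$.

\begin{proposition}\label{prop:Q}
For every $\delta>0$ there exist $\beta_0$ and $L_0$ such that $Q(\Lambda,\mathcal N_L)>1-\delta$ for $\beta\ge\beta_0$ and $L\ge L_0$.
\end{proposition}

\begin{proof}
Define
\[
\ell_k=\exp(\kappa^k)\,,\qquad N_k=2^{k^2}\,,\qquad K_k=2^{2k-1}\,,
\]
so that $N_{k+1}=4K_kN_k$. A \emph{$k$-box} is a product of $d$ integer intervals, each containing between $\ell_k$ and $\ell_{k+1}$ sites. Let $Q_k$ be the infimum of $Q(A,N_k)$ over all $L$ and all $k$-boxes $A\subset\Lambda$.

A $(k+1)$-box $B$ can be partitioned into boxes $A_i$ with sides in $[\ell_k,3\ell_k]$. For all large $k$ these are $k$-boxes, and
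\[
p_i\le(3\ell_k/\ell_{k+1})^d\le1/K_k\,,\qquad
\beta^2s_{xy}|A_i||A_j|\;\ge\; c_0\,\ell_{k+2}^{-d-\alpha}\,\ell_k^{2d}\;=\;c_0\,\ell_k^{\gamma}\;\ge\; N_k^2
\]
for $x\ne y$ in $B$. The threshold for $k$ is independent of $\beta$ and $L$. Proposition~\ref{prop:step} now gives
\[
Q_{k+1}\;\ge\; Q_k-Ck^32^{-k/4}\,.
\]
Choose $k_0$ above the threshold such that the sum of these errors over $k\ge k_0$, plus $n^2/N_{k_0}$, is less than $\delta/2$. By Lemma~\ref{lem:start} there is a $\beta_0$ such that $Q_{k_0}\ge1-n^2/N_{k_0}-\delta/2$ for $\beta\ge\beta_0$. Then $Q_k>1-\delta$ for all $k\ge k_0$.

If $L\ge\ell_{k_0}$, the box $\Lambda$ is a $k$-box for some $k$ with $k_0\le k\le\log\log L/\log\kappa$. For this $k$ we have $N_k\le\mathcal N_L$.
\end{proof}

\subsection{Symmetry breaking: proof of Theorem~\ref{thm:main}}
By Proposition~\ref{prop:Q} there is a measurement $h$ with $|\eta|\le\mathcal N_L$ and
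\begin{equation}\label{good}
\E\norm{\avg{\sigma_\Lambda}_h}^2\;\ge\;1-\delta\,.
\end{equation}
Since $\E|h_x|^2=\eta_x^2+n\eta_x$, this proves (ii).

For (i), let $S'$ be a sample from $\avg{\cdot}_h$, independent of $S$ given $(J,h)$. The expected overlap of $S$ and $S'$ is the left-hand side of \eqref{good}. Given $J$, both configurations have law $\avg{\cdot}$. The expected relative entropy of their joint law with respect to the product law is
\[
I(S;S'\,|\,J)\;\le\; I(S;h\,|\,J)\;\le\;\mathcal N_L/2\,.
\]
The Gibbs variational principle therefore gives
\[
\psi(\lambda)\;:=\;\E\log\avg{\mathrm e^{\lambda L^dq}}\;\ge\;\lambda L^d(1-\delta)-\mathcal N_L/2\,.
\]
As $\psi$ is convex and $\psi(0)=0$, we conclude that $\lambda L^dq_L(\lambda)=\lambda\psi'(\lambda)\ge\psi(\lambda)$. \qed

\subsection{Correlations: proof of Theorem~\ref{thm:chi}}
Let $h$ satisfy \eqref{good} with $\delta=1/2$, and set $t=c_0L^{d-\alpha}/2$. By \eqref{s} we may write
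\[
\beta J_{xy}\;=\;L^{-d}(X_{xy}+X_{yx})+\beta\widetilde J_{xy}\,,
\]
where the $\Lambda\times\Lambda$ matrix $X$ has independent $N(0,t)$ entries and is independent of $\widetilde J$. With $\Phi=\sigma_\Lambda\sigma_\Lambda^{\mathsf T}$, the Gibbs weight depends on $X$ through $\mathrm e^{X\cdot\Phi}$. The diagonal of $X$ contributes a factor independent of the spins, which we include in $Z$.

We apply Lemma~\ref{lem:ibp}, with $\cG$ generated by $\widetilde J$, $S$ and $h$, and with
\[
b=V=\Phi(S)\,,\qquad F=\log Z(0)\,,\qquad \iota=\log\frac{Z(h)}{Z(0)}-\frac{|\eta|}2\,.
\]
Put $\tau=\E\norm{\avg{\Phi}}^2=L^{-d}\chi_L$. Since $\Phi$ is positive semidefinite, $\partial_VF=V\cdot\avg{\Phi}$ is nonnegative, and $\E|\partial_VF|=\tau$. Similarly $|\partial_V\iota|\le1$. By \eqref{density} and Lemma~\ref{lem:info} we have $\E|\iota|\le2\mathcal N_L$.

With $m=\avg{\sigma_\Lambda}_h$ we have $\avg{\Phi}_h\ge mm^{\mathsf T}$, so that $\norm{\avg{\Phi}_h}^2\ge\norm m^4/n$. Hence
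\[
\E\,\partial_V\iota\;=\;\E\norm{\avg{\Phi}_h}^2-\tau\;\ge\;\frac1{4n}-\tau\,.
\]
Thus either $\tau\ge1/(8n)$, or $(8n)^{-2}\le8\mathcal N_L(t^{-1/2}+2\tau)$. Since $\mathcal N_L\,t^{-1/2}\to0$, in both cases $\tau\ge c/\mathcal N_L$ for large $L$. \qed

\section{Extension to other spin distributions and boundary conditions}

Sections~\ref{sec:prelim}--\ref{sec:order} use only the lower bound in \eqref{s}, the Gaussian law of $J$, and the constraint $|S_x|=1$. They use neither the product structure of $\mathrm dS$ nor its invariance. We have therefore proved the following.

\begin{theorem}
Theorems~\ref{thm:main} and \ref{thm:chi} remain valid, with the same constants, if $\mathrm dS$ is replaced by any probability measure on configurations of unit vectors that does not depend on $J$. The measure may depend on $\beta$ and $L$.
\end{theorem}

This covers fixed boundary conditions, couplings with nonzero means, and additional interactions independent of $J$. It also covers the long-range Potts glass, in which the spins point to the vertices of a regular simplex. In that case $q_L(0)=0$, and the theorem shows that the permutation symmetry of the colours is broken.

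\appendix
\section{Absence of order}\label{app}

In this appendix $\avg{\cdot}^\lambda$ denotes the Gibbs measure of two copies $(S,S')$ with the additional weight $\exp(\lambda\sum_xS_x\cdot S'_x)$.

\subsection{Proof of Proposition~\ref{prop:high}}
Say that a function $G(S,S')$ has \emph{parity $U$} if it is odd in $S'_x$ for $x\in U$ and even in $S'_x$ for the other sites. We claim that, in every subset of $\Lambda$ and for $0\le\lambda\le1$, each bounded deterministic $G$ of parity $U$ with $|U|$ odd satisfies
\begin{equation}\label{KS}
\E\big(\avg{G}^\lambda\big)^2\;\le\;\lambda^2\,4^{|U|}\,\norm G_\infty^2\,.
\end{equation}
We use induction on the number of sites. Pick $x\in U$. For $u\ne x$ let $\tau_u=\beta^2s_{xu}$ and $\beta J_{xu}=\sqrt{\tau_u}\,g_u$, and put $v_u=\sqrt{\tau_u}\,S_x\cdot S_u$ and $v'_u=\sqrt{\tau_u}\,S'_x\cdot S'_u$. Then $\avg G^\lambda$ is a quotient with numerator
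\[
\Big\langle\int G\,\mathrm e^{\lambda S_x\cdot S_x'}\prod_u(a_u+b_u)\,\mathrm dS_x\,\mathrm dS'_x\Big\rangle_-\,,\qquad
a_u=\mathrm e^{g_uv_u}\cosh(g_uv_u')\,,\quad b_u=\mathrm e^{g_uv_u}\sinh(g_uv'_u)\,,
\]
where $\avg{\cdot}_-$ is the coupled measure without the site $x$. The denominator is the same expression with $G=1$, and it is at least one by Jensen's inequality.

Expand $a_u$ and $b_u$ in the orthonormal Hermite polynomials of $g_u$, with coefficients $a_{u,k}$ and $b_{u,k}$. The $k$-th coefficient of $\mathrm e^{gv}$ is $\mathrm e^{v^2/2}v^k/\sqrt{k!}$. Hence, for $\tau_u\le1$,
\[
\sum_{k\ge0}\big(\norm{a_{u,k}}_\infty+2\norm{b_{u,k}}_\infty\big)^2\;\le\;(2\mathrm e^{2\tau_u}-1)^2+9\mathrm e^{4\tau_u}(\mathrm e^{4\tau_u}-1)\;\le\;\mathrm e^{C\tau_u}\,.
\]
Fix the Hermite indices $(k_u)$, and expand the product according to the set $W$ of sites at which $b$ is chosen. After integration over the site $x$, the term $W$ has parity $(U\setminus\{x\})\triangle W$. If $|W|$ is odd, only $\cosh(\lambda S_x\cdot S'_x)$ contributes, and the induction hypothesis applies. If $|W|$ is even, only $\sinh(\lambda S_x\cdot S'_x)$ contributes, and it is bounded by $\lambda\cosh1$. In both cases the $L^2$ norm of the averaged term is at most
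\[
\lambda\,(\cosh1)\,2^{|U|-1+|W|}\,\norm G_\infty\prod_{u\in W}\norm{b_{u,k_u}}_\infty\prod_{u\notin W}\norm{a_{u,k_u}}_\infty\,.
\]
We sum over $W$ by the triangle inequality and over $(k_u)$ by orthogonality, and obtain
\[
\E\big(\avg G^\lambda\big)^2\;\le\;\lambda^2(\cosh1)^2\,4^{|U|-1}\,\mathrm e^{C\beta^2C_0}\,\norm G_\infty^2\,.
\]
Since $(\cosh1)^2<4$, this proves \eqref{KS} for small $\beta$.

Taking $G=S_x\cdot S'_x$ gives $q_L(\lambda)\le2\lambda$. By $O(n)$ invariance, $q_L'(0)=L^d\,\E\avg{q^2}=\chi_L/n$. Hence $\chi_L\le2n$. \qed

\subsection{Proof of Proposition~\ref{prop:MW}}
We follow Mermin \cite{Mer}. Let $\Omega$ generate the rotations in a coordinate plane of $\R^n$, and let $\Pi=-\Omega^2$ be the projection onto that plane. Fix $z\in\Lambda$ and a finitely supported function $f$ on $\Z^d$ with $f_z=1$. The vector field $\mathcal D=\sum_{x\in\Lambda}f_x(\Omega S_x)\cdot\nabla_{S_x}$ preserves $\mathrm dS$. If $\mathrm e^{\mathcal W}$ is the weight of $\avg{\cdot}^\lambda$, then integration by parts gives
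\[
\avg{\mathcal DG}^\lambda=-\avg{G\,\mathcal D\mathcal W}^\lambda\,,\qquad
\avg{(\mathcal D\mathcal W)^2}^\lambda=-\avg{\mathcal D^2\mathcal W}^\lambda\,.
\]
Take $G=(\Omega S_z)\cdot S'_z$. The Cauchy--Schwarz inequality and Gaussian integration by parts yield
\begin{align*}
\E\big(\avg{S_z\cdot\Pi S'_z}^\lambda\big)^2
&\;\le\;\beta\sum_{\{x,y\}}(f_x-f_y)^2\,\E\big[J_{xy}\avg{S_x\cdot\Pi S_y}^\lambda\big]+\lambda\sum_xf_x^2\\
&\;\le\;2\beta^2\sum_{\{x,y\}}s_{xy}(f_x-f_y)^2+\lambda\sum_xf_x^2\,.
\end{align*}
We extend the last two sums to $\Z^d$, use translates of a single $f$ for all $z$, and sum over the coordinate planes. Letting $L\to\infty$ and then $\lambda\downarrow0$, we get
\[
\qEA(\beta)^2\;\le\; C\beta^2\sum_{\{x,y\}\subset\Z^d}s_{xy}(f_x-f_y)^2\,.
\]
For $d\le2$ and $\alpha\ge d$, the random walk with jump rates $s_{xy}$ is recurrent by the Chung--Fuchs criterion. Equivalently, the infimum of the right-hand side over finitely supported $f$ with $f_0=1$ is zero. \qed

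\end{document}
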